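\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}[definition]{Condition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\ST}{\overline{\mathrm{ST}}}
\DeclareMathOperator{\Spec}{Spec}
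\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

\title{Existence of moduli spaces for stacks with non-reductive stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{2}
\maketitle

\begin{abstract}
We work over an algebraically closed field of characteristic zero. We give necessary and sufficient valuative criteria for a reduced algebraic stack with affine diagonal to have a separated moduli space to which functions on closed substacks extend. The stabilisers are arbitrary: no reductivity, grading or flatness is assumed. This is a non-reductive counterpart of the existence theorem of Alper, Halpern-Leistner and Heinloth. The moduli spaces concerned include good moduli spaces and the quotients given by the $\hat U$-theorem, and they are \'etale locally GIT quotients by Levi subgroups of the stabilisers. As applications, we construct separated coarse moduli spaces for sheaves with stable Harder--Narasimhan factors, of any length, and for isolated hypersurface singularities with fixed Milnor number. We also show that Qiao's stabiliser condition in the $\hat U$-theorem is necessary for a quotient of this kind.
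\end{abstract}

\tableofcontents

\section{Introduction}

Fix an algebraically closed field $\Bbbk$ of characteristic zero, and consider a linear algebraic group with unipotent radical $U$ acting on a $\Bbbk$-scheme. Non-reductive geometric invariant theory builds quotients under two hypotheses. The first is that a one-parameter subgroup acts on $\mathrm{Lie}(U)$ with positive weights and contracts the scheme onto its fixed locus. The second is that the $U$-stabilisers form a flat family. The basic result is the $\hat U$-theorem of B\'erczi, Doran, Hawes and Kirwan \cite{BDHK18,BDHK16}. Qiao \cite{Qia22} proved it for projective schemes, under a condition on stabilisers called CDRS. Hamilton, Hoskins and Jackson \cite{HHJ26} gave a relative version, and Modin \cite{Mod25} and Cooper and Modin \cite{CM26} extended it to stacks with a weak action of $\Theta=[\mathbb A^1/\Gm]$. A main purpose of the theory is to construct moduli spaces of unstable objects \cite{Jac21,HJ21,Qia22b}.

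These results give sufficient conditions for a quotient to exist. For reductive stabilisers there is a complete answer. Building on the theorem of Keel and Mori \cite{KM97} for finite inertia, Alper, Halpern-Leistner and Heinloth \cite{AHLH23} proved that a stack has a separated good moduli space exactly when it is $\Theta$-reductive and S-complete. Their conditions force closed points to have reductive stabilisers, so they do not cover non-reductive quotients. This gap is discussed in \cite[\S1.1]{CM26}, which also reports forthcoming work of Rydh on a general notion of topological moduli space. We know of no earlier necessary and sufficient valuative criterion that allows non-reductive stabilisers.

In Section \ref{sec:wg}, we call $\pi:\cX\to X$ a \emph{weakly good moduli space} if $\pi_*\cO_\cX=\cO_X$ and, \'etale locally on $X$, every function on a closed substack of $\cX$ comes from $X$. This is the property by which invariants separate closed orbits in reductive GIT. It holds for good moduli spaces and for the quotients of non-reductive GIT. We show that it is equivalent to a Luna-type description of $X$ in terms of Levi subgroups of the stabilisers (Theorem \ref{thm:local}).

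In Section \ref{sec:exist}, we prove the main theorem (Theorem \ref{thm:main}). A reduced stack has a separated weakly good moduli space if and only if the following hold for families over $\Bbbk[[t]]$, up to ramified base change:
\begin{itemize}
\item every family has a filtration whose associated graded family has closed generic fibre;
\item two generically isomorphic families have filtrations whose associated graded families differ by an elementary modification.
\end{itemize}
The test stacks are those of \cite{AHLH23}. There, \emph{every} generic filtration and \emph{every} generic isomorphism must extend, whereas here we only ask for suitable ones to exist. As in \cite{KM97,AHLH23}, the moduli space is glued from local quotients, which we obtain from the slice theorem of Alper, Hall and Rydh \cite{AHR20}. The new difficulty is that a slice is only equivariant for a Levi subgroup and is not \'etale over the stack. We must show that the unipotent radical fixes the Levi invariants. This comes from Borel's fixed point theorem, applied on a blow-up (Lemma \ref{lem:key}). Section \ref{sec:examples} shows that pointwise and topological versions of the criteria do not give a moduli space.

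In Section \ref{sec:appl}, we deduce a Keel--Mori theorem for arbitrary affine stabilisers (Corollary \ref{cor:coarse}) and the necessity of CDRS (Proposition \ref{prop:cdrs}). We then construct moduli spaces of sheaves of any Harder--Narasimhan length. Every sheaf with stable factors lies in one of them (Theorem \ref{thm:sheaves}). Finally, we show that Hertling's moduli problem for hypersurface singularities, which he solved analytically, has an algebraic solution (Theorem \ref{thm:sing}).

\section{Weakly good moduli spaces}\label{sec:wg}

A \emph{stack} is an algebraic stack of finite type over $\Bbbk$ with affine diagonal. Algebraic spaces are quasi-separated and of finite type over $\Bbbk$. Reductive groups may be disconnected. Stacks need not be reduced in this section.

\subsection{Points and arcs}

Let $\cX$ be a stack, let $\Omega\supseteq\Bbbk$ be algebraically closed, and let $y,z\in\cX(\Omega)$. We say that $y$ \emph{specialises} to $z$ if $z$ lies in the closure of $y$ in $\cX_\Omega$, and that $y$ is \emph{closed} if it is closed in $\cX_\Omega$. Every geometric point specialises to a closed one.

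\begin{lemma}\label{lem:constr}
Let $P\to\cX$ be a smooth surjection from an affine scheme. There is a constructible subset of $P\times P$ whose $\Omega$-points, for every $\Omega$, are the pairs $(y,z)$ such that $y$ specialises to $z$ in $\cX$.
\end{lemma}
\begin{proof}
Let $Z\subseteq P^3$ be the constructible set of triples $(y,z,p)$ with $y\cong p$ in $\cX$, and put $Z'=Z\cup\{p=z\}$. As $P\to\cX$ is open, $y$ specialises to $z$ exactly when the fibre of $Z$ over $(y,z)$ is dense in that of $Z'$. This is a constructible condition by \cite[9.5.3]{EGA}.
\end{proof}

By Chevalley's theorem, any condition built from equations, isomorphism and specialisation, using logical connectives and quantifiers over geometric points, therefore defines a constructible set independent of $\Omega$. We use this without further comment.

Put $R_m=\Bbbk[[t^{1/m}]]$ and let $K$ be the algebraically closed field of Puiseux series. An \emph{arc} $\xi$ in $\cX$ is an $R_m$-point for some $m$. We always allow $m$ to be replaced by a multiple, and we write $R$ for $R_m$ and $\varpi$ for $t^{1/m}$. An arc has a \emph{generic point} $\xi_K\in\cX(K)$ and a \emph{special point} $\xi_0\in\cX(\Bbbk)$. Every $\Bbbk$-point in the closure of a constructible set is the special point of an arc whose generic point lies in the set.

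Let $x\in\cX(\Bbbk)$ be closed, with stabiliser $G$. Let $\fm\subseteq\cO_\cX$ be the ideal of $BG$ and put $\cX_n=\mathbb V(\fm^{n+1})$. A \emph{formal function at $x$} is an element $g\in\varprojlim\Gamma(\cX_n,\cO)$. It has a value $g(\xi)\in R$ on each arc $\xi$ with special point $x$.

\subsection{Slices for Levi subgroups}

Let a reductive group $L$ act on a finitely generated $\Bbbk$-algebra $A$, and write
\[
q:\cW=[\Spec A/L]\longrightarrow W=\Spec A^L.
\]
This is a good moduli space \cite{Alp13}. In particular, $q$ is universally closed and universal for maps to algebraic spaces, and its formation commutes with base change on $W$. The fibre over a geometric point $a$ has a unique closed point, which we call $w_a$.

\begin{lemma}\label{lem:GIT}
\begin{itemize}
\item[(1)] Let $\alpha$ be an arc in $W$ and let $y\in\cW(K)$ lie over $\alpha_K$. Then $\alpha$ lifts to an arc in $\cW$ with generic point $y$ and special point $w_{\alpha_0}$.
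\item[(2)] Let $\fn\subseteq A$ be an $L$-stable ideal. For each $r$, we have $(\fn^n)^L\subseteq(\fn^L)^r$ when $n\gg0$.
\end{itemize}
\end{lemma}
\begin{proof}
For (1), we may assume that $y$ is a point of $\Spec A$ over the fraction field of $R$. Let $Z$ be the closure of its orbit in $\Spec(A\otimes_{A^L}R)$. The image of $Z$ in $\Spec R$ is closed, so $Z$ contains the closed orbit of the special fibre. The orbit of $y$ is open and dense in $Z$. Take a curve in $Z$ which passes through a point of the closed orbit and meets the orbit of $y$, and normalise it.

For (2), the $A^L$-algebra $\bigoplus_n(\fn^n)^L$ is finitely generated, say in degrees at most $d$. Then $(\fn^n)^L\subseteq(\fn^L)^{\lceil n/d\rceil}$.
\end{proof}

Now let $x\in\cX(\Bbbk)$ be closed, and choose a Levi decomposition $G=U\rtimes L$ of its stabiliser. By \cite[Theorem 1.1]{AHR20}, there are an affine $L$-scheme $\Spec A$, a fixed point $w$, and a smooth affine morphism
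\[
f:\cW=[\Spec A/L]\longrightarrow\cX,\qquad f(w)=x,\qquad f^{-1}(BG)=BL,
\]
inducing the inclusion $L\subseteq G$ at $w$. We call $f$ a \emph{slice at $x$}. Put $o=q(w)$, and let $\fn\subseteq A$ be the ideal of $w$. To \emph{shrink} the slice is to replace $W$ by an affine open neighbourhood of $o$. Since $f$ is flat and $\fm A=\fn$, there are injections and $L$-equivariant isomorphisms
\begin{equation}\label{eq:gr}
\Gamma(\cX_n,\cO)\hookrightarrow(A/\fn^{n+1})^L,\qquad \fm^n/\fm^{n+1}\cong\fn^n/\fn^{n+1}.
\end{equation}

\subsection{Statement and proof of the local structure theorem}

\begin{definition}\label{def:wg}
A morphism $\pi:\cX\to X$ to an algebraic space is a \emph{weakly good moduli space} if, for every affine scheme $X'$ \'etale over $X$ and every closed substack $\cZ\subseteq\cX\times_XX'$, the map
\[
\Gamma(X',\cO)\longrightarrow\Gamma(\cZ,\cO)
\]
is surjective, and is bijective when $\cZ=\cX\times_XX'$.
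\end{definition}

\begin{theorem}\label{thm:local}
For a morphism $\pi:\cX\to X$ to an algebraic space, the following are equivalent:
\begin{itemize}
\item[(1)] $\pi$ is a weakly good moduli space;
\item[(2)] $X$ has an \'etale cover by schemes $W=\Spec A^L$, with $L$ reductive, each admitting a smooth surjection $[\Spec A/L]\to\cX\times_XW$ over $W$.
\end{itemize}
When they hold, every slice at a closed point of $\cX$ becomes a chart as in (2) after shrinking.
\end{theorem}
\begin{proof}
Assume (2). The condition in Definition \ref{def:wg} concerns the map of quasi-coherent sheaves $\cO_{X'}\to\pi_*\cO_\cZ$, so it is \'etale local on $X'$. We may thus assume that $X'$ maps to one of the $W$. Let $\tilde\cZ\subseteq\cW\times_WX'$ be the preimage of $\cZ$, and consider
\[
\Gamma(X',\cO)\longrightarrow\Gamma(\cZ,\cO)\longrightarrow\Gamma(\tilde\cZ,\cO).
\]
The second map is injective. As $L$ is reductive, the composite is surjective, and it is bijective when $\cZ$ is the whole stack. This gives (1).

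Assume (1). We proceed in three steps.

\emph{Step 1: the fibres.} We show that $\pi$ is closed after any \'etale base change. We may take $X$ affine. Suppose that $\cZ$ is closed and that a $\Bbbk$-point $a$ lies in $\overline{\pi(\cZ)}\setminus\pi(\cZ)$. Choose a closed integral curve $C\ni a$ with generic point in $\pi(\cZ)$, and an integral closed substack $\cZ'\subseteq\cZ$ mapping dominantly to $C$. Some regular function on $C\setminus\{a\}$ does not extend to $C$. Its pull-back to $\cZ'$ does not come from $X$, a contradiction.

Since $\pi$ is closed and $\pi_*\cO_\cX=\cO_X$, it is surjective. The fibre over a $\Bbbk$-point has only one closed point, because the function equal to $0$ on one and $1$ on another could not come from $X$. Hence an open substack containing that closed point contains the whole fibre, and so contains the preimage of a neighbourhood in $X$.

\emph{Step 2: slices are unramified over $X$.} Take a slice at a closed point $x$, and put $a=\pi(x)$. Then $\pi f=eq$ for a morphism $e:W\to X$. We regard $\cX_n$ as a closed substack of $\cX\times_XX'$, where $X'$ is an affine \'etale neighbourhood of $a$.

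Put $V=\fm^n/\fm^{n+1}$ with $n\geq1$. A $G$-submodule $V'\subseteq V$ is an ideal of $\cO_{\cX_n}$, and an element of $(V/V')^G$ is a function on the corresponding closed substack. It extends to a function on $\cX_n$, which vanishes on $\cX_{n-1}$ and so lies in $V^G$. Therefore $V^G\to(V/V')^G$ is surjective for all $V'$. Taking $V'\supseteq V^G$, we see that $V/V^G$ has no trivial composition factor. As $U$ acts trivially on simple $G$-modules, the number of trivial composition factors of $V$ is $\dim V^L$. Hence $V^L=V^G$.

Elements of $V^G$ come from $X'$. By \eqref{eq:gr} and induction on $n$, the map $\Gamma(X',\cO)\to(A/\fn^{n+1})^L$ is surjective. Lemma \ref{lem:GIT}(2) now shows that $e$ is surjective on cotangent spaces at $o$, so it is unramified there.

\emph{Step 3: slices are \'etale over $X$.} By Step 2, we can choose $X'$ so that an open neighbourhood $W'$ of the point over $o$ in $W\times_XX'$ is a closed subscheme of $X'$. The morphism $\cW\times_WW'\to\cX\times_XX'$ is smooth, and its image contains $x$. By Step 1, it is surjective after shrinking $X'$. The ideal of $W'$ then pulls back to zero on $\cX\times_XX'$, so it is zero. Thus $e$ is \'etale at $o$.

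Shrink the slice so that $e$ is \'etale. Then $\cW\to\cX\times_XW$ is smooth, and by Step 1 it is surjective after shrinking again. These charts cover $X$, because $\pi$ is surjective.
\end{proof}

\begin{corollary}\label{cor:props}
Let $\pi:\cX\to X$ be a weakly good moduli space.
\begin{itemize}
\item[(1)] $\pi$ is surjective, universally closed, and universal for maps to algebraic spaces. It remains weakly good after base change on $X$.
\item[(2)] Each geometric fibre has a unique closed point. Over a point $a$ of a chart, this is the image of $w_a$.
\item[(3)] $\pi_*$ preserves coherence. If $\cX$ is smooth, then $X$ has rational singularities.
\item[(4)] If all stabilisers are unipotent, then $\pi$ is a gerbe and $\cX$ has smooth inertia.
\end{itemize}
\end{corollary}
\begin{proof}
Work in the charts of Theorem \ref{thm:local}. Part (1) follows from the same properties of $q$ and descent. For (2), the preimage in $\cW$ of a closed point of the fibre is closed and non-empty, so it contains $w_a$. For (3), the direct image of a sheaf embeds in the direct image of its pull-back to $\cW$, and the second claim is Boutot's theorem \cite{Bou87}. In (4) the Levi subgroups are trivial, so $\cX\times_XW\to W$ has a section which is smooth and surjective. It is therefore the classifying stack of a smooth group scheme over $W$.
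\end{proof}

\begin{remark}
Good moduli spaces are weakly good. Closed substacks and functions on a gerbe come from its base, so a gerbe followed by a good moduli space is weakly good. By \cite[Theorem 1.1]{CM26}, the quotients of non-reductive GIT have this form.

The definition also allows unipotent stabilisers to jump. Let $U\rtimes L$ act on $\Spec A$, and suppose that a central one-parameter subgroup of $L$ has positive weights on $\mathrm{Lie}(U)$ and non-positive weights on $A$. Then $U$ fixes $A^L$. Hence $\Spec A^L$ is a weakly good moduli space for $[\Spec A/U\rtimes L]$, whatever the stabilisers are.
\end{remark}

\section{Existence}\label{sec:exist}

\subsection{The two valuative conditions}

Following \cite{AHLH23}, consider the stacks
\[
\Theta_R=[\Spec R[s]/\Gm],\qquad \ST_R=\big[\Spec\big(R[u,v]/(uv-\varpi)\big)/\Gm\big],
\]
where $s,u,v$ have weights $-1,1,-1$. An arc $\xi$ \emph{degenerates} to $\xi'$ if some morphism $\Theta_R\to\cX$ restricts to $\xi$ at $s=1$ and to $\xi'$ at $s=0$. Two arcs \emph{differ by an elementary modification} if they are the restrictions of some morphism $\ST_R\to\cX$ to the open substacks $u\neq0$ and $v\neq0$. For sheaves, a degeneration replaces a family by the graded family of a filtration, and elementary modifications generalise those in Langton's theorem.

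We call the next two conditions \emph{weak $\Theta$-reductivity} and \emph{weak S-completeness}.

\begin{condition}\label{cond:T}
Every arc in $\cX$ degenerates to an arc whose generic point is closed.
\end{condition}

\begin{condition}\label{cond:S}
If $\xi,\eta$ are arcs in $\cX$ with $\xi_K\cong\eta_K$, then they degenerate to arcs $\xi',\eta'$ which differ by an elementary modification.
\end{condition}

Constant degenerations and modifications are allowed. No compatibility with a chosen isomorphism $\xi_K\cong\eta_K$ is required. Thus both conditions hold for $BG$ with $G$ any linear algebraic group, whereas $BG$ is S-complete only when $G$ is reductive.

\begin{proposition}\label{prop:nec}
A stack with a separated weakly good moduli space satisfies Conditions \ref{cond:T} and \ref{cond:S}.
\end{proposition}
\begin{proof}
A chart $\cW$ of Theorem \ref{thm:local} is $\Theta$-reductive and S-complete by \cite[Theorem A]{AHLH23}. This means that morphisms to $\cW$ extend across the closed points of $\Theta_R$ and $\ST_R$. By the Hilbert--Mumford theorem over $K$ and $\Theta$-reductivity, an arc in $\cW$ lying over an arc $\alpha$ in $W$ degenerates to one with generic point $w_{\alpha_K}$.

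Given an arc $\xi$ in $\cX$, lift $\pi\xi$ to an arc $\alpha$ in some $W$. Then lift $(\xi,\alpha)$ along the smooth surjection $\cW\to\cX\times_XW$. The previous paragraph and Corollary \ref{cor:props}(2) give Condition \ref{cond:T}.

If $\xi_K\cong\eta_K$, then $\pi\xi=\pi\eta$ as $X$ is separated. So both arcs lift to $\cW$ over the same $\alpha$. The lifts degenerate to arcs with generic point $w_{\alpha_K}$, and these differ by an elementary modification by S-completeness.
\end{proof}

\subsection{Closed points and formal functions}

Until Section \ref{sec:mainthm}, we assume that $\cX$ is reduced and satisfies Conditions \ref{cond:T} and \ref{cond:S}.

\begin{lemma}\label{lem:chain}
\begin{itemize}
\item[(1)] Every geometric point $y$ specialises to a unique closed point $c(y)$.
\item[(2)] If $\xi,\eta$ are arcs with $c(\xi_K)\cong c(\eta_K)$, then $c(\xi_0)\cong c(\eta_0)$.
\item[(3)] If moreover $\xi_0$ and $\eta_0$ are the same closed point $x$, then $g(\xi)=g(\eta)$ for every formal function $g$ at $x$.
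\end{itemize}
\end{lemma}
\begin{proof}
A degeneration specialises both the generic and the special point of an arc. If two arcs differ by an elementary modification, their special points have a common specialisation, namely the image of the closed point of $\ST_R$.

For (1), it suffices to treat $\Bbbk$-points, by constructibility. Suppose that $y$ specialises to closed points $x_1,x_2$. There are arcs with generic point $y$ and special points $x_1,x_2$. Degenerations do not change these special points, so Condition \ref{cond:S} gives $x_1\cong x_2$.

In the situation of (2), apply Condition \ref{cond:T} to both arcs, and then Condition \ref{cond:S}. We obtain a chain
\[
\xi\rightsquigarrow\xi'\rightsquigarrow\xi'',\qquad \eta\rightsquigarrow\eta'\rightsquigarrow\eta''
\]
of degenerations, where $\xi''$ and $\eta''$ differ by an elementary modification. Part (2) follows from (1).

In (3), all six arcs have special point $x$. Each link of the chain is a morphism $\mathcal T\to\cX$, with $\mathcal T=\Theta_R$ or $\ST_R$, sending the fibre $\varpi=0$ into $\{x\}$. So $\mathcal T\otimes_RR/\varpi^r$ maps to some $\cX_n$. The ring of functions on $\mathcal T\otimes_RR/\varpi^r$ is $R/\varpi^r$. Hence $g$ has the same value modulo $\varpi^r$ at both ends of the link, for every $r$.
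\end{proof}

Let $f:\cW\to\cX$ be a slice, or a finite disjoint union of slices. For a geometric point $a$ of $W$, put $\gamma(a)=c(f(w_a))$. Then $c(f(y))\cong\gamma(q(y))$ for every geometric point $y$ of $\cW$.

\begin{lemma}\label{lem:closed}
For a closed point $x\in\cX(\Bbbk)$, the following subsets are closed:
\[
\cF_x=\{y:c(y)\cong x\}\subseteq\cX,\qquad D=\{(a,b):\gamma(a)\cong\gamma(b)\}\subseteq W\times W.
\]
\end{lemma}
\begin{proof}
Both are constructible, so we can test with arcs. For $\cF_x$, compare a given arc with the constant arc $x$ using Lemma \ref{lem:chain}(2). For $D$, lift the two components of an arc to $\cW$ by Lemma \ref{lem:GIT}(1), and use Lemma \ref{lem:chain}(2) again.
\end{proof}

We give $\cF_x$ and $D$ their reduced structures.

\subsection{Invariants of the Levi subgroup}

Fix one slice at $x$. We will show that the elements of $A^L$ are also invariant in the directions of the unipotent radical. The main step is the following.

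\begin{lemma}\label{lem:key}
Let $\cF\subseteq\cX$ be a closed substack containing $x$. Suppose that every arc in $\cF$ with special point $x$ degenerates to an arc with generic point $x$. Then $o$ is an isolated point of $q(f^{-1}\cF)$.
\end{lemma}
\begin{proof}
A degeneration of an arc in $\cF$ stays in $\cF$, because the locus $s\neq0$ is schematically dense in $\Theta_R$. So we may replace $\cX$ by $\cF$ and $A$ by the corresponding quotient. We will not use the standing assumptions on $\cX$.

Let $B=\bigoplus_d\fm^d/\fm^{d+1}$, a finitely generated graded $G$-algebra. It suffices to show that $B^L$ is finite dimensional. Indeed, by \eqref{eq:gr} the ideals $(\fn^n)^L$ are then eventually constant. By Lemma \ref{lem:GIT}(2), so are the powers of the maximal ideal $\fn^L$ of $o$. As $B^L$ is finitely generated, we may suppose for a contradiction that some $p\in B_d^L$ with $d>0$ is not nilpotent.

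Let $V\subseteq B_d$ be the $G$-module generated by $p$, which is the span of $Up$. Let $V'\subseteq V$ be the span of the elements $uv-v$ with $u\in U$ and $v\in V$. It is a $G$-submodule, and $V'\neq V$ because $U$ is unipotent. Thus $V/V'$ is the trivial module spanned by $p$. Let
\[
\fm^{d+1}\subseteq\mathcal J'\subseteq\mathcal J\subseteq\fm^d
\]
be the ideals corresponding to $V'$ and $V$. Then $\mathcal J/\mathcal J'\cong\cO_{BG}$ is generated by one global section.

We construct an arc which distinguishes $\mathcal J$ from $\mathcal J'$. Consider the graded subalgebra $\bigoplus_nV^n$ of $B$. Its $\mathrm{Proj}$ is a projective $U$-scheme, and is non-empty because $p$ is not nilpotent. By Borel's theorem it has a fixed point. This point is given by a $U$-invariant linear form on $V$, which must vanish on $V'$. The surjection
\[
\bigoplus_n(\mathcal JA)^n\longrightarrow\bigoplus_nV^n
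\]
makes it a point over $w$ of the blow-up of $\Spec A$ along $\mathcal JA$. At this point no element of $\mathcal J'A$ generates the ideal of the exceptional divisor. The exceptional divisor is nowhere dense, so there is an arc through the point which is not contained in it. Its image is an arc $\xi$ in $\cF$ with
\begin{equation}\label{eq:JJ}
\xi_0=x,\qquad \mathcal J'R\neq\mathcal JR.
\end{equation}

By hypothesis, some morphism $\Theta_R\to\cF$ degenerates $\xi$ to an arc with generic point $x$. The ideals $\mathcal JR[s]$ and $\mathcal J'R[s]$ are homogeneous, and their quotient is generated by one element of weight zero. Hence
\[
\mathcal JR[s]=\mathcal J'R[s]+hR[s]\qquad\text{for some }h\in R.
\]
Setting $s=1$ and using \eqref{eq:JJ}, we find $h\neq0$. On the other hand, $h\in\fm R[s]$, and $\fm$ pulls back to zero along the arc at $s=0$. So $h=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:formal}
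For every $n$, the injection $\Gamma(\cX_n,\cO)\to(A/\fn^{n+1})^L$ is bijective. Thus every element of $A^L$ defines a formal function at $x$.
\end{proposition}
\begin{proof}
By Condition \ref{cond:T}, Lemma \ref{lem:key} applies to $\cF_x$. The fibre of $\mathrm{pr}_1:D\to W$ over $o$ is $q(f^{-1}\cF_x)$. Hence $(o,o)$ lies in the open subset $D'\subseteq D$ where $\mathrm{pr}_1$ is quasi-finite.

Let $T=\Spec A\times_\cX\cW$. This is a reduced scheme, smooth over $\Spec A$, with a diagonal section $\sigma$. Its fibre $T_w=G/L\cong U$ is connected. The two projections give a morphism $(q_1,q_2):T\to D$, which sends $T_w$ to $(o,o)$. Let $T'$ be the preimage of $D'$. For each $y\in\sigma^{-1}(T')$, take the connected component of $\sigma(y)$ in the fibre $T'_y$, and let $T^0$ be the union of these components. By \cite[15.6.5]{EGA}, $T^0$ is open, and it contains $T_w$.

On a geometric fibre of $T^0$, the map $q_1$ is constant, so $q_2$ takes finitely many values. The fibre is connected and meets $\sigma$, so $q_1$ and $q_2$ agree on its points. As $T^0$ is reduced, $q_1=q_2$ on $T^0$.

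Therefore the two pull-backs of $g\in A^L$ agree on $T\times_\cX\cX_n$, which is supported on $T_w$. By smooth descent, $g$ modulo $\fn^{n+1}$ comes from $\cX_n$. Finally, $A^L$ surjects onto $(A/\fn^{n+1})^L$.
\end{proof}

\subsection{The \'etale equivalence relation}

\begin{lemma}\label{lem:shrink}
After shrinking a slice at $x$, the following hold:
\begin{itemize}
\item[(1)] the diagonal $\Delta$ is open in $D$;
\item[(2)] $f(w_a)$ is closed for every geometric point $a$ of $W$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\xi,\eta$ be arcs in $\cW$ with special point $w$. Lemma \ref{lem:chain}(3) and Proposition \ref{prop:formal} give
\begin{equation}\label{eq:sep}
c(f\xi_K)\cong c(f\eta_K)\quad\Longrightarrow\quad q\xi=q\eta.
\end{equation}

Let $(\alpha,\beta)$ be an arc in $D$ with special point $(o,o)$. Lift $\alpha$ and $\beta$ by Lemma \ref{lem:GIT}(1). Then \eqref{eq:sep} gives $\alpha=\beta$. So $(o,o)$ is not in the closure of $D\setminus\Delta$, and (1) holds after shrinking.

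The set of $a$ for which (2) fails is constructible. Suppose that it contains the generic point of an arc $\alpha$ with $\alpha_0=o$. Lift $\alpha$ to an arc $\xi$ with special point $w$. By Condition \ref{cond:T}, $f\xi$ degenerates to an arc with closed generic point, and the special point is still $x$. As $f$ is smooth, this arc is $f\eta$ for some $\eta$ with special point $w$. By \eqref{eq:sep}, $q\eta=\alpha$. Hence the closed point $f\eta_K$ specialises to $f(w_{\alpha_K})$, so $f(w_{\alpha_K})$ is closed. This contradiction shows that (2) holds near $o$.
\end{proof}

The images of such slices are open and contain all closed points, so finitely many of them cover $\cX$. From now on $f:\cW\to\cX$ is their disjoint union. Both conclusions of Lemma \ref{lem:shrink} remain true for it.

\begin{proposition}\label{prop:etale}
The closed subscheme $D\subseteq W\times W$ is an \'etale equivalence relation.
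\end{proposition}
\begin{proof}
It is an equivalence relation on geometric points. Since $\Delta$ is open in $D$, its classes are discrete, so $\mathrm{pr}_1:D\to W$ is quasi-finite. The diagonal of $\mathrm{pr}_1$ is an open subset of $D\times_WD$, being the preimage of $\Delta$ under $(a,b,b')\mapsto(b,b')$.

Fix a $\Bbbk$-point $(a,b)$ of $D$. By \'etale localisation of quasi-finite morphisms, there are an affine \'etale neighbourhood $(W_1,a_1)$ of $a$ and an open subscheme $D_1\subseteq W_1\times_WD$, finite over $W_1$, whose only point over $a_1$ is $(a_1,b)$. The complement of the diagonal in $D_1\times_{W_1}D_1$ is closed and has no point over $a_1$. After shrinking $W_1$, the morphism $D_1\to W_1$ is therefore injective on geometric points.

We construct a section of it. Put $\cW_1=\cW\times_WW_1$. The reduced stack $\cW_1\times_\cX\cW$ maps to $W_1\times_WD$. Let $\mathcal R$ be the open preimage of $D_1$. The projection $\mathcal R\to\cW_1$ is smooth. Its image contains $w_{a_1}$, because $f(w_a)\cong f(w_b)$ by Lemma \ref{lem:shrink}(2). As $\cW_1\to W_1$ is closed, we may shrink $W_1$ so that this projection is surjective.

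The two morphisms $\mathcal R\times_{\cW_1}\mathcal R\to D_1$ agree on geometric points, and their source is reduced, so they are equal. Thus $\mathcal R\to D_1$ descends to $\cW_1$. Since $D_1$ is affine, it descends further to a section $W_1\to D_1$. This section is a surjective closed immersion into a reduced scheme, hence an isomorphism.

So $\mathrm{pr}_1$ is \'etale, and by symmetry so is $\mathrm{pr}_2$. The schemes $W$, $D$ and $D\times_WD$ are now all reduced, so the axioms of an equivalence relation hold scheme-theoretically.
\end{proof}

\subsection{Statement and proof of the main theorem}\label{sec:mainthm}

\begin{theorem}\label{thm:main}
Let $\cX$ be a reduced algebraic stack of finite type over $\Bbbk$ with affine diagonal. Then $\cX$ has a separated weakly good moduli space $\pi:\cX\to X$ if and only if Conditions \ref{cond:T} and \ref{cond:S} hold. In that case, $X$ is proper if and only if every $K$-point of $\cX$ is the generic point of an arc.
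\end{theorem}
\begin{proof}
The conditions are necessary by Proposition \ref{prop:nec}. Assume that they hold. By Proposition \ref{prop:etale}, $X=W/D$ is a separated algebraic space of finite type, with an \'etale cover $W\to X$. Since $\cW\times_\cX\cW$ maps to $D$, the morphism $\cW\to X$ descends to $\pi:\cX\to X$.

The induced morphism $\cW\to\cX\times_XW$ is smooth. Let $(y,a)$ be a geometric point of its target. By the definition of $D$, we have $c(y)\cong\gamma(a)$, and $\gamma(a)=f(w_a)$ by Lemma \ref{lem:shrink}(2). So $(y,a)$ specialises to the image of $w_a$. The image of $\cW$ is open, so it contains $(y,a)$. By Theorem \ref{thm:local}, $\pi$ is a weakly good moduli space.

The separated space $X$ is proper exactly when each of its $K$-points extends to an arc. Every $K$-point of $X$ lifts to $\cX$. By Lemma \ref{lem:GIT}(1), applied in a chart, a $K$-point $y$ of $\cX$ extends to an arc exactly when $\pi(y)$ does. This proves the last claim.
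\end{proof}

\begin{remark}
Reducedness cannot be dropped from a criterion stated in terms of arcs. Let $c\in\Ga$ act on $\Spec\Bbbk[y,\epsilon]/(\epsilon^2)$ by $y\mapsto y+c\epsilon$. The reduction of the quotient stack is $\mathbb A^1\times B\Ga$, so both conditions hold. The inertia is not flat, so there is no weakly good moduli space, by Corollary \ref{cor:props}(4).
\end{remark}

\subsection{Two examples with one grading weight}\label{sec:examples}

Condition \ref{cond:T} asks for a filtration over $R$. One might hope to replace our two conditions by the following weaker ones:
\begin{itemize}
\item each geometric point $y$ specialises to a unique closed point $c(y)$, and does so along a morphism from $\Theta$;
\item for each arc $\xi$, the point $c(\xi_K)$ extends to an arc and determines $c(\xi_0)$.
\end{itemize}
These do not suffice. Let $\hat U=\Ga\rtimes\Gm$ act on $V=\Bbbk^2\oplus\Bbbk^2$ by
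\[
(y,z)\longmapsto\big(s^ay,\ s^b(z+cy)\big),\qquad (a,b)=(-1,2)\ \text{ or }\ (-2,1).
\]
Put $\delta=\det(y,z)$. Then $\Bbbk[V]^{\Ga}=\Bbbk[y_1,y_2,\delta]$, and $\delta$ scales by $s^{a+b}$. Each point with $\delta=0$ is driven to the origin by a one-parameter subgroup of $\hat U$. The locus $\delta\neq0$ is a $\hat U$-torsor over $\mathbb A^2\setminus\{0\}$, by means of $\psi=\delta y$ in the first case and $\psi=y/\delta^2$ in the second.

Consider an arc on which $\delta$ vanishes at the special point only. In the first case $\psi$ tends to $0$. In the second case $\psi$ tends to infinity, because $\mathrm{ord}(y)\leq\mathrm{ord}(\delta)$. So in both cases the orbits with $\delta\neq0$ are closed. Moreover, $c(\xi_0)$ is given by the limit of $\psi$ when this exists in $\mathbb A^2\setminus\{0\}$, and is the origin otherwise. Both stacks $[V/\hat U]$ therefore satisfy the weaker conditions. Neither satisfies Condition \ref{cond:T}: the conclusion of Lemma \ref{lem:key} fails for $\cF=\{\delta=0\}$, on which the $\Gm$-invariant $y_1^bz_1^{-a}$ is not constant.

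In the second case $y_1,y_2,\delta$ all scale by negative powers of $s$. So every formal function at the origin is constant, and \emph{every morphism from $[V/\hat U]$ to an algebraic space is constant}. The space of closed orbits is obtained from $\mathbb P^2\setminus\{0\}$ by collapsing the line at infinity.

In the first case $\psi:V\to\mathbb A^2$ separates the closed orbits, although it is not weakly good. Theorem \ref{thm:main} does not cover quotients of this kind. The two examples show that their existence depends on the sizes of the weights.

\section{Applications}\label{sec:appl}

\subsection{Geometric quotients}

\begin{corollary}\label{cor:coarse}
Let $\cX$ be a reduced stack in which any two arcs with isomorphic generic points are isomorphic. Then $\cX$ has a separated coarse moduli space, and it is weakly good.

In particular, let a linear algebraic group $H$ act on a reduced separated scheme $Y$ of finite type. If any two arcs in $Y$ which are conjugate under $H(K)$ are conjugate under some $H(R_m)$, then a geometric quotient $Y/H$ exists as a separated algebraic space.
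\end{corollary}
\begin{proof}
If a $\Bbbk$-point $y$ specialises to $z$, some arc has generic point $y$ and special point $z$. It is isomorphic to the constant arc, so $z\cong y$. By constructibility, all geometric points are closed. Conditions \ref{cond:T} and \ref{cond:S} now hold with constant degenerations and modifications. Apply Theorem \ref{thm:main}. By Corollary \ref{cor:props}, $\pi$ is bijective on geometric points and universal for maps to algebraic spaces.
\end{proof}

\subsection{The CDRS condition}

Let $\hat U=U\rtimes\Gm$, where $\Gm$ has weights $w_1>\cdots>w_n>0$ on $\fu=\mathrm{Lie}(U)$. Let $\fu_i$ be the sum of the weight spaces of weight at least $w_i$, with corresponding subgroup $U_i$. Let $\hat U$ act linearly on a polarised projective scheme $Y$, possibly non-reduced, and let $Y^0$ be the non-vanishing locus of the sections of maximal weight. For a subspace $\mathfrak v\subseteq\fu$, let $Q(\mathfrak v)$ be the cokernel of the infinitesimal action $\Omega_{Y^0}\to\mathfrak v^*\otimes\cO_{Y^0}$. When $Y^0$ is connected, the CDRS condition of \cite[\S2]{Qia22} is equivalent to local freeness of all the $Q(\fu_i)$.

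\begin{proposition}\label{prop:cdrs}
If $Y^0$ is connected, the following are equivalent:
\begin{itemize}
\item[(1)] the CDRS condition holds;
\item[(2)] $[Y^0/U]$ has a weakly good moduli space;
\item[(3)] $Q(\fu)$ is locally free.
\end{itemize}
\end{proposition}
\begin{proof}
Assume (1). By \cite[\S\S2.2--2.3]{Qia22}, the quotient $Y^0\to Y^0/U$ is locally a tower of trivial torsors under subgroups of the groups $U_i/U_{i-1}$. Invariant closed subschemes and their invariant functions descend through the tower, also after \'etale base change. This gives (2).

Assume (2). The stabiliser scheme is smooth over $Y^0$ by Corollary \ref{cor:props}(4). Its sheaf of relative differentials restricts to $Q(\fu)$ along the identity section, which gives (3).

Assume (3). Cover $Y^0$ by invariant affine opens $\Spec B$, where $B$ has non-positive weights. On such an open, $Q=Q(\fu)$ is a graded projective module. By the graded Nakayama lemma, $Q\cong B\otimes_{B_0}\bar Q$ with $\bar Q$ graded and projective over $B_0$. Now $Q(\fu_i)$ is the quotient of $Q$ by the submodule generated by $(\fu/\fu_i)^*$. As $B$ has non-positive weights, this is the submodule generated by all elements of weight greater than $-w_i$. Hence $Q(\fu_i)\cong B\otimes_{B_0}\bar Q_{\leq-w_i}$ is projective, which gives (1).
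\end{proof}

\subsection{Sheaves of fixed Harder--Narasimhan type}

Let $(Y,\cO(1))$ be a polarised projective scheme. Fix a Harder--Narasimhan type $\tau=(P_1,\dots,P_l)$ for pure sheaves. Consider sheaves $E$ whose Harder--Narasimhan filtration $0=E_0\subset\cdots\subset E_l=E$ has Gieseker stable factors $F_j=E_j/E_{j-1}$ with Hilbert polynomials $P_j$. Families of such filtered sheaves with flat factors form a stack. Prescribing the integers
\[
a_j=\dim\End(E_j),\qquad b_j=\dim\Hom(F_j,E_{j-1}),\qquad 1\leq j\leq l,
\]
defines a reduced locally closed substack $\cS_{\tau,a,b}$. Finitely many of these partition the stack.

Moduli spaces for $l=2$ are constructed in \cite{Jac21,Qia22b}. Higher lengths are treated in \cite{HJ21,HHJ26,CM26} under assumptions on unipotent stabilisers. For instance, \cite{CM26} requires the unipotent automorphism groups of an object and of its associated graded to have equal dimensions. We make no such assumption, but we do not construct projective completions. Stratifying by ranks to obtain unipotent quotients goes back to Greuel and Pfister \cite{GP93}, and our use of Grassmannians resembles Huisgen-Zimmermann's for modules with simple top \cite{HZ07}.

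\begin{theorem}\label{thm:sheaves}
For all $\tau,a,b$, the stack $\cS_{\tau,a,b}$ has a separated coarse moduli space. Its irreducible components are quasi-projective varieties.
\end{theorem}
\begin{proof}
We use the following fact about a semilocal ring $\Lambda$:
\begin{equation}\label{eq:unit}
\Lambda e=\Lambda e'\text{ in a $\Lambda$-module}\quad\Longrightarrow\quad e'\in\Lambda^\times e.
\end{equation}
Indeed, if $e'=\lambda e$, then $\Lambda\lambda+\mathrm{Ann}(e)=\Lambda$, so $\lambda+\mathrm{Ann}(e)$ contains a unit by Bass's lemma \cite[Lemma 6.4]{Bas64}.

Let $\cS_j$ be the stack defined by the first $j$ entries of $\tau,a,b$, with $\cS_0=\Spec\Bbbk$ and $a_0=0$. Let $\mathcal N_j$ be the reduced stack of stable sheaves with Hilbert polynomial $P_j$. It is a $\Gm$-gerbe over a quasi-projective scheme $N_j$ \cite[\S4.3]{HL10}. Let $\mathcal B\subseteq\cS_{j-1}\times\mathcal N_j$ be the reduced substack of pairs $(A,B)$ with $\dim\Hom(B,A)=b_j$. There is a morphism $\cS_j\to\mathcal B$ sending $E_j$ to $(E_{j-1},F_j)$.

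\emph{Step 1: a subbundle.} Take $m'\gg m\gg0$, and let $I$ be the kernel of $H^0(B(m))\otimes\cO(-m)\to B$. On $\mathcal B$ there is a map of vector bundles
\[
\Hom\big(H^0(B(m)),H^0(A(m))\big)\longrightarrow\Hom\big(H^0(I(m')),H^0(A(m'))\big).
\]
Over any affine base, its kernel is $\Hom(B,A)$, and $\Ext^1(B,A)$ embeds naturally in its cokernel $\mathcal C$. The map has constant rank and $\mathcal B$ is reduced, so $\mathcal C$ is a vector bundle. In the same way, $\Lambda=\End(A)$ is a vector bundle whose formation commutes with base change.

Let $e\in\Ext^1(B,A)$ be the class of $E_j$. At a geometric point, an endomorphism of $E_j$ preserves $A$ and acts on $B$ by a scalar. A pair consisting of $\lambda\in\Lambda$ and a scalar $\beta$ arises in this way exactly when $\lambda e=\beta e$. The endomorphisms inducing $(0,0)$ form $\Hom(B,A)$. Hence
\[
\dim\Lambda e=a_{j-1}+b_j+1-a_j.
\]
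This is constant, so $\mathcal E=\Lambda e$ is a subbundle of $\mathcal C$ on $\cS_j$.

\emph{Step 2: arcs.} We check the hypothesis of Corollary \ref{cor:coarse} by induction on $j$. Take two arcs in $\cS_j$ with isomorphic generic points. By induction and the separatedness of $N_j$, they are extensions of the same $B$ by the same $A$ over $R$, with classes $e,e'$. The submodules $\Lambda e$ and $\Lambda e'$ of $\mathcal C_R$ agree over $K$. They are direct summands by Step 1, so they are equal. By \eqref{eq:unit}, an automorphism of $A$ carries $e$ to $e'$, and the arcs are isomorphic.

So $\cS_j$ has a separated coarse moduli space $M_j$. The inertia of $\cS_j$ is open in the vector bundle $\End(E_j)$, hence smooth, and so $\cS_j\to M_j$ is a gerbe.

\emph{Step 3: an ample bundle.} Let $Z$ be an irreducible component of $M_j$, with preimage $\cZ\subseteq\cS_j$. The smooth group scheme $\mathcal G=\Aut(A)\times\Aut(B)$ over $\cZ$ acts on $\mathcal E$, and the inertia acts through it. The action on the factors $F_i$ gives a homomorphism $\mathcal G\to\Gm^j$ with fibrewise unipotent kernel. So at the geometric generic point, every character of $\mathcal G$ comes from $\Gm^j$. We can therefore choose integers $n>0$ and $n_i$ such that $\mathcal G$ acts trivially on
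\[
\mathcal L=(\det\mathcal E)^{-n}\otimes\bigotimes_{i\leq j}\big(\det H^0(F_i(m))\big)^{n_i}
\]
at the generic point. As $\mathcal G$ is flat over the integral stack $\cZ$, it acts trivially everywhere. Thus $\mathcal L$ descends to $Z$.

Let $T$ be an affine scheme, \'etale over the coarse space of $\mathcal B$, with a lift $T\to\mathcal B$. Such schemes cover the coarse space. Since $\mathcal E$ is $\mathcal G$-stable, it defines a morphism from $Z_T$ to a Grassmannian of $\mathcal C_T$. This morphism is separated, and injective on geometric points by \eqref{eq:unit}. It is therefore quasi-affine by Zariski's main theorem. Since $\mathcal G$ acts trivially on $\mathcal L$, the bundle $\mathcal L$ on $Z_T$ is the pull-back of the $n$th power of the Pl\"ucker bundle, up to a line bundle from $T$.

Hence $\mathcal L$ is ample relative to $M_{j-1}\times N_j$. By induction, $Z$ maps into a quasi-projective closed subspace of $M_{j-1}\times N_j$. So $Z$ is quasi-projective.
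\end{proof}

\subsection{Isolated hypersurface singularities}

Let $\Bbbk=\mathbb C$, and fix integers $n$, $\mu$ and $N\geq\mu+1$. Let $C_\mu$ be the reduced quasi-affine scheme of $N$-jets of germs $(\mathbb C^n,0)\to(\mathbb C,0)$ having an isolated critical point with Milnor number $\mu$. Let $H$ be the group of $N$-jets of coordinate changes. By finite determinacy, the $H$-orbits in $C_\mu$ are the right equivalence classes of such germs.

Scaling grades the unipotent radical of $H$, but it does not contract $C_\mu$, since the zero jet is missing. So the $\hat U$-theorem does not apply to $C_\mu$. Algebraic moduli spaces were constructed in \cite{GHP95} for semiquasihomogeneous singularities with fixed principal part. In general, Hertling constructed the quotient as a complex analytic space.

We use the following results of his, from \cite[Theorem 13.15]{Her02} and \cite[Theorems 4.3 and 4.4]{Her11}. The orbit space of each connected component of $C_\mu$ is Hausdorff. It is the quotient of a moduli space of marked singularities by a properly discontinuous group action. Near a marked germ $f$, the latter space is identified with the $\mu$-constant stratum $S$ in a semiuniversal unfolding of $f$. The isotropy group there is finite, and acts through coordinate changes which preserve $f$.

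\begin{theorem}\label{thm:sing}
The geometric quotient $C_\mu/H$ exists as a separated algebraic space of finite type over $\mathbb C$. It is a coarse moduli space for $[C_\mu/H]$.
\end{theorem}
\begin{proof}
Fix $f\in C_\mu$. Taking jets at the critical point gives a holomorphic germ $j:(S,0)\to(C_\mu,f)$. By versality, there are holomorphic germs $r:(C_\mu,f)\to(S,0)$ and $h:(C_\mu,f)\to(H,1)$ with
\[
g=h(g)\cdot j(r(g)).
\]
Hertling's results give a finite subset $\Phi\subseteq\mathrm{Stab}_H(f)$ with the following property: jets $g,g'$ near $f$ lie in the same orbit exactly when $r(g')=r(\varphi g)$ for some $\varphi\in\Phi$.

The orbit relation in $C_\mu\times C_\mu$ is constructible and classically closed, so it is Zariski closed. Let $\xi,\eta$ be arcs which are conjugate under $H(K)$. Then $(\xi,\eta)$ is an arc in this relation. After translating $\eta$, we may assume $\xi_0=\eta_0=f$. The reduced germ of the relation at $(f,f)$ is the finite union of the germs $\{r(g')=r(\varphi g)\}$. As $R$ is a domain, the arc lies in one of them. Then
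\[
\eta=h(\eta)\,h(\varphi\xi)^{-1}\varphi\cdot\xi,
\]
so $\xi$ and $\eta$ are conjugate under $H(R)$. Corollary \ref{cor:coarse} applies.
\end{proof}

\renewcommand{\refname}{Bibliography}
\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{BDHK18}

\bibitem[AHLH23]{AHLH23} J. Alper, D. Halpern-Leistner and J. Heinloth. Existence of moduli spaces for algebraic stacks. \emph{Invent. Math.} 234 (2023), 949--1038.

\bibitem[AHR20]{AHR20} J. Alper, J. Hall and D. Rydh. A Luna \'etale slice theorem for algebraic stacks. \emph{Ann. of Math.} 191 (2020), 675--738.

\bibitem[Alp13]{Alp13} J. Alper. Good moduli spaces for Artin stacks. \emph{Ann. Inst. Fourier} 63 (2013), 2349--2402.

\bibitem[Bas64]{Bas64} H. Bass. $K$-theory and stable algebra. \emph{Publ. Math. IH\'ES} 22 (1964), 5--60.

\bibitem[BDHK16]{BDHK16} G. B\'erczi, B. Doran, T. Hawes and F. Kirwan. Projective completions of graded unipotent quotients. arXiv:1607.04181.

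\bibitem[BDHK18]{BDHK18} G. B\'erczi, B. Doran, T. Hawes and F. Kirwan. Geometric invariant theory for graded unipotent groups and applications. \emph{J. Topol.} 11 (2018), 826--855.

\bibitem[Bou87]{Bou87} J.-F. Boutot. Singularit\'es rationnelles et quotients par les groupes r\'eductifs. \emph{Invent. Math.} 88 (1987), 65--68.

\bibitem[CM26]{CM26} G. Cooper and L. Modin. Intrinsic non-reductive geometric invariant theory and moduli spaces of principal bundles with non-reductive structure groups. arXiv:2610.38837.

\bibitem[EGA]{EGA} A. Grothendieck. \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie. \emph{Publ. Math. IH\'ES} 28 (1966).

\bibitem[GHP95]{GHP95} G.-M. Greuel, C. Hertling and G. Pfister. Moduli spaces of semiquasihomogeneous singularities with fixed principal part. arXiv:alg-geom/9503013.

\bibitem[GP93]{GP93} G.-M. Greuel and G. Pfister. Geometric quotients of unipotent group actions. \emph{Proc. London Math. Soc.} 67 (1993), 75--105.

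\bibitem[Her02]{Her02} C. Hertling. \emph{Frobenius manifolds and moduli spaces for singularities}. Cambridge University Press, 2002.

\bibitem[Her11]{Her11} C. Hertling. $\mu$-constant monodromy groups and marked singularities. \emph{Ann. Inst. Fourier} 61 (2011), 2643--2680.

\bibitem[HHJ26]{HHJ26} E. Hamilton, V. Hoskins and J. Jackson. Relative geometric invariant theory: reductive and non-reductive. arXiv:2609.05942.

\bibitem[HJ21]{HJ21} V. Hoskins and J. Jackson. Quotients by parabolic groups and moduli spaces of unstable objects. arXiv:2111.07429.

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn. \emph{The geometry of moduli spaces of sheaves}. Second edition, Cambridge University Press, 2010.

\bibitem[HZ07]{HZ07} B. Huisgen-Zimmermann. Classifying representations by way of Grassmannians. \emph{Trans. Amer. Math. Soc.} 359 (2007), 2687--2719.

\bibitem[Jac21]{Jac21} J. Jackson. Moduli spaces of unstable objects: sheaves of Harder--Narasimhan length 2. arXiv:2111.07428.

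\bibitem[KM97]{KM97} S. Keel and S. Mori. Quotients by groupoids. \emph{Ann. of Math.} 145 (1997), 193--213.

\bibitem[Mod25]{Mod25} L. Modin. Moduli spaces for $\Theta$-strata and non-reductive quotients. arXiv:2505.22812.

\bibitem[Qia22a]{Qia22} Y. Qiao. GIT for actions of graded unipotent groups on algebraic $\Bbbk$-schemes. arXiv:2204.13884.

\bibitem[Qia22b]{Qia22b} Y. Qiao. A GIT construction of moduli spaces of sheaves of length 2. arXiv:2212.08303.

\end{thebibliography}
\end{document}
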